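\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\rk}{rk}
\renewcommand\phi\varphi
\renewcommand\epsilon\varepsilon

\begin{document}
\title{Expanders and split-injectivity for locally compact groupoids}
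\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Deprez and Li showed that uniform embeddability of a locally compact group into Hilbert space implies split-injectivity of its Baum-Connes assembly map with coefficients. We find the exact hypothesis for this conclusion, for all second countable locally compact Hausdorff groupoids with a Haar system. The assembly map is split-injective for all separable coefficients if and only if the groupoid has a $\gamma$-element, if and only if no expander embeds weakly into its fibres. In particular, split-injectivity is a coarse invariant of second countable locally compact groups. No \'etale or smooth structure is assumed, and the unit space need not be compact.
\end{abstract}
\maketitle

\section{Introduction}

Since the work of Yu \cite{Yu00}, large scale geometry has been one of the main sources of injectivity results for the Baum-Connes assembly map. For a countable group, this map is split-injective with all coefficients when the group has property A, by a theorem of Higson \cite{H00}, and more generally when it embeds uniformly into Hilbert space, by a theorem of Skandalis, Tu and Yu \cite{STY02}. Tu showed that such groups even have a $\gamma$-element \cite{Tu04}. Chabert, Echterhoff and Oyono-Oyono \cite{CEO04} extended Higson's theorem to locally compact second countable (l.c.s.c.) groups that are amenable at infinity. These are precisely the exact ones \cite{BCL17}. Deprez and Li \cite[Theorem 3.5]{DL15} obtained split-injectivity for every l.c.s.c.\ group that embeds uniformly into Hilbert space.

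For discrete groups, injectivity is known under weaker assumptions. Kasparov and Yu \cite{KY12} replaced Hilbert space by any Banach space with their property (H), and Deng \cite{D22} treated extensions of uniformly embeddable groups. On the negative side, Higson, Lafforgue and Skandalis \cite{HLS02} used expanders to disprove the conjecture with coefficients. Expanders are also an obstruction to property (H) \cite{BG26}, and a counterexample to injectivity without coefficients was announced recently \cite{OA26}. Less is known for groupoids. Tu proved split-injectivity for bolic foliations \cite{Tu99a} and the full conjecture for groupoids with the Haagerup property \cite{Tu99b}. Higson's theorem has been extended to \'etale groupoids that are strongly amenable at infinity, see \cite{B20,BP24,M26}. These last extensions, like the theorem of Deprez and Li, use a going-down principle, which to our knowledge is not available for general locally compact groupoids.

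We prove the following result (theorem \ref{main}). \emph{Let $G$ be an l.c.s.c.\ Hausdorff groupoid with a Haar system. The assembly map of $G$ is split-injective for all separable coefficients if and only if $G$ has a $\gamma$-element, if and only if no expander embeds weakly into the fibres of $G$.} Thus the theorem of Deprez and Li holds for all these groupoids, and in particular for all foliations with a Hausdorff holonomy groupoid (corollary \ref{cor:ue}). Moreover, its hypothesis is replaced by one that is necessary as well as sufficient. The new hypothesis is strictly weaker than uniform embeddability, by an example of Arzhantseva and Tessera \cite{AT15}. We do not decide when the assembly map is merely injective, and we do not treat non-Hausdorff groupoids.

The proof avoids the going-down principle. In section \ref{sec:exp} we turn the absence of expanders into a family of non-linear maps on the regular representation, which are almost invariant at their approximate fixed points. The first step is a duality argument of the kind used by Ostrovskii \cite{Os09} and Tessera \cite{Te09}. The second is the multiplicative weights method from learning theory \cite{FS97}. In section \ref{sec:dirac} we construct a Dirac element for every groupoid, using a Fock space version of the deformation of Higson and Kasparov \cite{HK01}, see also \cite{Tu99b}. In section \ref{sec:bc} the non-linear maps give a Bott element, an idea that we take from \cite{KY12}. For the converse we use the ghost projection and the mapping cone of \cite{HLS02}, and we add a divisibility argument that excludes every splitting, natural or not.

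\section{Expanders in locally compact groupoids}\label{sec:exp}

This section contains the geometric part of the argument. Its goal is theorem \ref{fixed}, which plays the role that negative type functions play in \cite{DL15}.

From now on, $G$ is an l.c.s.c.\ Hausdorff groupoid with unit space $X$, range and source maps $r,s$, and left Haar system $(\lambda^x)$. We write $G^x=r^{-1}(x)$ and $G_x=s^{-1}(x)$, and $\lambda_x$ is the image of $\lambda^x$ under inversion. All $G$-spaces are l.c.s.c.\ and Hausdorff, and their anchor maps are denoted by $\rho$. Every proper $G$-space $Z$ has a \emph{cut-off function} \cite{Tu99a}. This is a continuous function $c\geq0$ on $Z$ with $\int c(g^{-1}z)\,d\lambda^{\rho(z)}(g)=1$ for all $z$, such that $\{(g,z):z\in C,\ c(g^{-1}z)\neq0\}$ is precompact for every compact $C\subseteq Z$.

We call $K\subseteq G$ \emph{symmetric} if $K=K^{-1}\supseteq r(K)$. We fix symmetric compact sets $K_n\subseteq\operatorname{int}K_{n+1}$ whose union is $G$. A subset $B$ of a fibre $G^x$ is \emph{$L$-small} if $B^{-1}B\subseteq L$.

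\begin{defi}
An \emph{expander} is a sequence of finite graphs $\Theta_n$ of uniformly bounded degree, with $|\Theta_n|\to\infty$, for which there is $c>0$ such that every set $T$ of vertices has at least $c\min(|T|,|\Theta_n\setminus T|)$ boundary edges. A \emph{weak embedding} of it into $G$ is a sequence of maps $\phi_n:\Theta_n\to G^{x_n}$, with $x_n\in X$, such that
\begin{itemize}
\item there is a compact $K\subseteq G$ with $\phi_n(a)^{-1}\phi_n(b)\in K$ for all $n$ and all adjacent $a,b\in\Theta_n$;
\item for every compact $L\subseteq G$ we have $\sup\{|\phi_n^{-1}(B)|:B\text{ is $L$-small}\}/|\Theta_n|\to0$.
\end{itemize}
We say that $G$ \emph{contains no expanders} if no expander has a weak embedding into $G$.
\end{defi}

Let $H$ be the continuous field of Hilbert spaces $H_x=L^2(G^x,\lambda^x)\otimes\ell^2$, on which $G$ acts by left translation. Decomposing $\ell^2$, we write $H=\bigoplus_{n\geq0}H^{(n)}$, where each $H^{(n)}$ is a copy of $H$. The components of a vector $v$ are denoted by $v^{(n)}$, and we put $v'=v-v^{(0)}$. Let
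\[\Omega_x=\{(v,\tau)\in H_x\times[0,\infty):\norm v\leq\tau\}.\]
With the weak topology in $v$, the union $\Omega$ of the $\Omega_x$ is a $G$-space, and $(\rho,\tau):\Omega\to X\times[0,\infty)$ is a proper map. For $\omega=(v,\tau)\in\Omega_x$ and $\xi\in H_x$ we define $d(\omega,\xi)\geq0$ by
\[d(\omega,\xi)^2=\tau^2-2\re\ip v\xi+\norm\xi^2=(\tau^2-\norm v^2)+\norm{v-\xi}^2 .\]
Note that $\norm{v-\xi}\leq d(\omega,\xi)$ and $\tau\leq\norm\xi+d(\omega,\xi)$. We fix $\delta=10^{-3}$ and consider the open invariant set
\[W=\{(v,\tau)\in\Omega:\ \tau<1+2\delta,\ \ \|v^{(0)}\|>\tfrac45-2\delta\}.\]
On $W$ we have $\norm{v'}<0.61$. The action on $W$ is proper, for the same reason as in the model of $\underline EG$ in \cite{KS03}. Indeed, for a compact $C\subseteq W$, lower semicontinuity of the norm gives a compact $L\subseteq G$ with $\norm{1_Lv}>0.79$ on $C$. If $\omega$ and $g^{-1}\omega$ are in $C$, then $L$ and $gL$ both carry more than half of $\norm v^2$, so $g\in LL^{-1}$.

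We write $\Prob(G^x)$ for the compactly supported probability measures on $G^x$. Continuity in such a measure will always refer to weak-$*$ convergence of measures on $G$ that are supported in a common compact set.

\begin{theo}\label{fixed}
Suppose that $G$ contains no expanders. Then there are vectors $F_t(\nu,\omega)\in H_x$ of norm at most $1$, for $t\geq1$, $x\in X$, $\nu\in\Prob(G^x)$ and $\omega\in\Omega_x$, such that $F$ is jointly norm continuous, each $F_t$ is equivariant, and the following holds.
\begin{itemize}
\item[$1)$] If $d(\omega,F_t(\nu,\omega))\leq\delta$, then $\omega\in W$.
\item[$2)$] If $t\geq n$, if $\nu,\nu'\in\Prob(G^x)$ are supported in $K_n$ and if $d(\omega,F_t(\nu,\omega))\leq\delta$, then
\[\norm{F_t(\nu,\omega)-F_t(\nu',\omega)}\leq1/n.\]
\end{itemize}
\end{theo}

The proof needs three lemmas. In all of them we assume that $G$ contains no expanders. The first one concerns a single measure on a single fibre.

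\begin{lem}\label{cut}
For every symmetric compact $K\subseteq G$ and $\epsilon>0$ there is a compact $L\subseteq G$ with the following property. Let $V\subseteq G^x$ be finite with $s(V)\subseteq K$, and let $\nu$ be a measure on $V$ of mass at most $1$ that gives mass at most $\frac12$ to every $L$-small set. Then there are unit vectors $f(g)$, $g\in V$, in a Hilbert space such that
\[\norm{f(g)-f(h)}\leq\epsilon\quad\text{if }g^{-1}h\in K,\qquad\text{and}\qquad\norm{\textstyle\int f\,d\nu}\leq\tfrac45 .\]
\end{lem}
\begin{proof}
Suppose that for every $n$ there is a counterexample $(V,\nu)$ with $L=K_n$. We construct a weakly embedded expander. The mass of $\nu$ exceeds $\frac45$, so after normalization $\nu$ is a probability measure that gives mass at most $\frac58$ to $K_n$-small sets. Join distinct $g,h\in V$ by an edge if $g^{-1}h\in K$.

\textbf{Step 1:} A weighted expander.
Call $A\subseteq V$ balanced if $\frac1{10}\leq\nu(A)\leq\frac9{10}$. Such sets exist because points have mass at most $\frac58$. Suppose that some random balanced set $A$ cuts each edge with probability at most $\epsilon^2/4$. Then the random variables $f(g)=2\cdot1_A(g)-1$, viewed in $L^2$, have the required properties, which is excluded. By the minimax theorem there is a probability measure $m$ on the edges with $m(\partial A)>\epsilon^2/4$ for all balanced $A$. We can take $m$ with rational values.

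Put $\eta=\epsilon^2/8$ and $\mu(g)=\sum_{e\ni g}m(e)$, so that $\mu(V)=2$. Choose $A$ maximal among the sets with $\nu(A)\leq\frac9{10}$ and $m(\partial A)\leq\eta\mu(A)$. It is not balanced, so $\nu(A)<\frac1{10}$. Let $Y=V\setminus A$, and let $\partial_Y$ denote the edge boundary inside $Y$. Maximality gives
\[m(\partial_YS)>\eta\mu(S)\qquad\text{for all non-empty }S\subseteq Y\text{ with }\nu(S)\leq\tfrac45 .\]
Clearing denominators, we regard $m$ as the multiplicity function of a multigraph on $Y$. If $\deg S$ is the sum of the degrees of the points of $S$ in this multigraph, then
\begin{equation}\label{eq:exp}
|\partial_YS|>\eta\deg S\qquad\text{for all non-empty }S\subseteq Y\text{ with }\nu(S)\leq\tfrac45 .
\end{equation}
In particular all degrees are positive, and $|\partial_YS|\geq\eta\min(\deg S,\deg(Y\setminus S))$ for every $S\subseteq Y$.

\textbf{Step 2:} Reduction to bounded degree.
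We use the replacement product. The vertices of $\Theta_n$ are the half-edges of the multigraph, and $\phi_n$ sends a half-edge to its endpoint in $Y$. We join the two halves of each edge. On each fibre of $\phi_n$ we place a graph of degree at most $d_0$ and expansion at least $c_0>0$. For suitable absolute constants, such graphs exist in every size.

Given $T\subseteq\Theta_n$, let $T'$ be the union of the fibres of which $T$ contains more than half. Then $|T\triangle T'|\leq|\partial T|/c_0$ and
\[\eta\min(|T'|,|\Theta_n\setminus T'|)\leq|\partial T'|\leq|\partial T|+|T\triangle T'|.\]
So the expansion of $\Theta_n$ is bounded below independently of $n$.

Fix a compact $L$ and $j\in\N$, and let $n$ be so large that $K^jLK^j\subseteq K_n$. If $B\subseteq Y$ is $L$-small, then its neighborhoods of radius at most $j$ in $Y$ are $K_n$-small. By \eqref{eq:exp}, their degrees grow by a factor at least $1+\eta$ in each step. Hence $|\phi_n^{-1}(B)|=\deg B\leq(1+\eta)^{-j}|\Theta_n|$. Taking $L=K$ and a single point for $B$, we also see that $|\Theta_n|\to\infty$. So $(\phi_n)$ is a weak embedding of an expander.
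\end{proof}

Next we choose these vectors continuously and equivariantly. A \emph{unit field} over a $G$-space $Z$ is a norm continuous equivariant map that assigns a unit vector $f(g,z)\in H_{\rho(z)}$ to each pair with $r(g)=\rho(z)$. It is \emph{$(K,\epsilon)$-slow on $C\subseteq Z$} if
\[\norm{f(g,z)-f(h,z)}\leq\epsilon\qquad\text{whenever }g^{-1}z,\,h^{-1}z\in C\text{ and }g^{-1}h\in K.\]

\begin{lem}\label{select}
For every symmetric compact $K\subseteq G$ and $\epsilon>0$ there is a compact $L\subseteq G$ with the following property. Let $Z$ be a proper $G$-space, let $C\subseteq Z$ be compact with $\rho(C)\subseteq K$, and let $b\geq0$ be a continuous function supported in $C$. Assume that the measures $d\nu_z(g)=b(g^{-1}z)\,d\lambda^{\rho(z)}(g)$ have mass at most $1$, and give mass at most $\frac12$ to $L$-small Borel sets. Then there is a unit field $f$ over $Z$ that is $(K,\epsilon)$-slow on $C$ and satisfies
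\[\norm{\textstyle\int f(g,z)\,d\nu_z(g)}\leq0.85\qquad\text{for all }z\in Z.\]
\end{lem}
\begin{proof}
Let $K'$ be a symmetric compact neighborhood of $K$, and let $\epsilon'=\min(\epsilon/6,0.01)$. Lemma \ref{cut} provides a set $L'$ for $(K',\epsilon')$. Let $L$ be a compact neighborhood of $L'$.

Fix $z_0\in Z$. The set $M=\{g\in G^{\rho(z_0)}:g^{-1}z_0\in C\}$ is compact, and $s(M)\subseteq K$. Take a finite partition of unity $(u_i)$ on $M$ and distinct points $g_i\in M$, where $u_i$ is supported so close to $g_i$ that, whenever $u_i(g)u_j(h)>0$,
\[g^{-1}h\in K\Rightarrow g_i^{-1}g_j\in K',\qquad g_i^{-1}g_j\in L'\Rightarrow g^{-1}h\in L.\]
By the second implication, lemma \ref{cut} applies to the measure with mass $\int u_i\,d\nu_{z_0}$ at $g_i$. Call the resulting vectors $f_i$. By the first implication, $\sum_ju_j(g)f_j$ is within $\epsilon'$ of $f_i$ when $u_i(g)>0$. Its normalization $f_{z_0}(g)$ therefore satisfies
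\[\norm{f_{z_0}(g)-f_{z_0}(h)}\leq5\epsilon'<\epsilon\quad\text{if }g^{-1}h\in K,\qquad\norm{\textstyle\int f_{z_0}\,d\nu_{z_0}}\leq\tfrac45+\epsilon'<0.85 .\]
Extend $f_{z_0}$ to a continuous map from $G$ to a finite dimensional unit ball, and add one coordinate to obtain unit vectors in $\ell^2$. By properness and compactness, both strict inequalities persist for all $z$ near $z_0$, where $M$ and $\nu_{z_0}$ are replaced by the set and the measure associated with $z$.

Choose a locally finite partition of unity $(\psi_j)$ on $Z$ subordinate to such neighborhoods of points $z_j$, and put $f'(g,z)=(\psi_j(z)^{1/2}f_{z_j}(g))_j\in\bigoplus_j\ell^2\cong\ell^2$. Using a cut-off function $c$ on $Z$, define
\[f(g,z)(a)=c(a^{-1}z)^{1/2}f'(a^{-1}g,a^{-1}z),\qquad a\in G^{\rho(z)}.\]
This is a unit field. Both operations replace the squares of the norms to be estimated by averages of such squares, so the two bounds still hold.
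\end{proof}

Lemma \ref{select} treats one measure at a time, so it need not give a uniform embedding. We now apply it repeatedly, with measures that depend on a given vector $v$. It is important that $L$ does not depend on $C$.

\begin{lem}\label{weights}
For every symmetric compact $K\subseteq G$ and $\epsilon>0$ there is a compact $L\subseteq G$ with the following property. Let $Z$ be a proper $G$-space, let $C\subseteq Z$ be compact with $\rho(C)\subseteq\operatorname{int}K$, and let $z\mapsto v(z)\in H_{\rho(z)}$ be equivariant and weakly continuous with $\norm{v(z)}\leq1$. Then there is a unit field $f$ over $Z$ that is $(K,\epsilon)$-slow on $C$, such that
\[\re\ip{f(g,z)+f(h,z)}{v(z)}\leq1.7\norm{v(z)}+3\epsilon\]
whenever $g^{-1}z,\,h^{-1}z\in C$ and $g^{-1}h\notin L$.
\end{lem}
\begin{proof}
Let $K'$ be a symmetric compact neighborhood of $K$, and let $L_0$ be a symmetric set given by lemma \ref{select} for $(K',\epsilon)$. Let $L_1$ be a symmetric compact neighborhood of $L_0$, and put $L=KL_1K$. Choose a continuous inversion invariant function $\psi:G\to[0,1]$ that is $0$ on $L_0$ and $1$ outside $L_1$. Choose $w\in C_c(Z,[0,1])$ with $w=1$ on $KC$ and $\rho(\supp w)\subseteq K'$. Put
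\[\pi_z(g,h)=w(g^{-1}z)\,w(h^{-1}z)\,\psi(g^{-1}h),\qquad g,h\in G^{\rho(z)}.\]
The function $z\mapsto\int w(g^{-1}z)\,d\lambda^{\rho(z)}(g)$ is continuous, invariant and zero outside $G\cdot\supp w$. So there is a constant $c_1$ with $1+\iint\pi_z\leq c_1$ for all $z$. There is also $c_2>0$ with $\lambda^x(K)\geq c_2$ for $x\in\rho(C)$. Fix $\alpha>0$ with $1+\log(c_1/c_2^2)\leq\alpha\epsilon$, and an integer $N\geq4\alpha^2$. Identify $H$ with $H^N$ and write $v=(v_1,\dots,v_N)$.

We construct unit fields $f_1,\dots,f_N$ by induction. Given the first $k\geq0$ of them, put
\begin{align*}
S_k(g,z)&=N^{-1/2}\sum_{j\leq k}\re\ip{f_j(g,z)}{v_j(z)},\\
\Phi_k(z)&=1+\iint\pi_z(g,h)\,e^{\alpha S_k(g,z)+\alpha S_k(h,z)}\,d\lambda^{\rho(z)}(g)\,d\lambda^{\rho(z)}(h).
\end{align*}
These functions are continuous and invariant. The integrand divided by $\Phi_k(z)$ defines a symmetric measure of mass less than $1$ on pairs. Let $\nu_z$ be its marginal. If $B$ is $L_0$-small, then $B\times B$ is a null set, so $\nu_z(B)\leq\frac12$ by symmetry. Lemma \ref{select} thus gives a unit field $f_{k+1}$ that is $(K',\epsilon)$-slow on $\supp w$ and whose $\nu_z$-integral has norm at most $0.85$.

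Complete the measure on pairs to a probability measure by adding an atom. Then $\Phi_{k+1}/\Phi_k$ is the expectation of $e^u$, where $u=0$ on the atom and
\[u(g,h)=\alpha N^{-1/2}\re\ip{f_{k+1}(g,z)+f_{k+1}(h,z)}{v_{k+1}(z)}.\]
Since $|u|\leq2\alpha N^{-1/2}\norm{v_{k+1}}\leq1$, we have $e^u\leq1+u+u^2$, and hence
\[\log\Phi_{k+1}-\log\Phi_k\leq1.7\,\alpha N^{-1/2}\norm{v_{k+1}}+\norm{v_{k+1}}^2 .\]
Summing over $k$ and using the Cauchy-Schwarz inequality, we obtain
\begin{equation}\label{eq:potential}
\log\Phi_N(z)\leq\log c_1+1.7\,\alpha\norm{v(z)}+1 .
\end{equation}

The unit field $f=N^{-1/2}(f_1,\dots,f_N)$ is $(K,\epsilon)$-slow on $KC$, and $S_N=\re\ip fv$. Let $g,h,z$ be as in the statement. Then $\pi_z=1$ on $gK\times hK$. On $gK$ and on $hK$, the function $S_N(\cdot,z)$ is within $\epsilon$ of its value at $g$ and at $h$, respectively. So
\[\log\Phi_N(z)\geq\log c_2^2+\alpha\big(S_N(g,z)+S_N(h,z)-2\epsilon\big).\]
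Together with \eqref{eq:potential} and the choice of $\alpha$, this is the required inequality.
\end{proof}

\begin{proof}[Proof of theorem \ref{fixed}]
\textbf{Step 1:} The choices.
Take a continuous function $\zeta\geq0$ on $G$ that is positive on $X$ and such that $r$ is proper on $\supp\zeta$. We regard $L^2(G^x)$ as a subspace of $H_x^{(0)}$. For $m\in\Prob(G^x)$, let $\xi_m\in H^{(0)}_x$ be the normalization of the non-zero vector $\int\zeta(g^{-1}\,\cdot\,)\,dm(g)$. The map $m\mapsto\xi_m$ is equivariant and norm continuous.

Put $\epsilon_n=\delta/n$, and let $L_n$ be given by lemma \ref{weights} for $(K_{n+3},\epsilon_n)$. We may assume that the $L_n$ increase and that $L_n\supseteq K_n$. Let $C_n$ be the set of all $\omega=(v,\tau)\in\Omega$ such that $\tau\leq1+\delta$ and $\re\ip{v^{(0)}}{\xi_m}\geq\frac45-\delta$ for some $m\in\Prob(G^{\rho(\omega)})$ supported in $K_nL_{n+1}$. These are increasing compact subsets of $W$. Choose $w_n\in C_c(W,[0,1])$ with $w_n=1$ on $K_nC_n$ and $\rho(\supp w_n)\subseteq K_{n+1}$. Now apply lemma \ref{weights} to $Z=W$, to $C=\bigcup_{j\leq n+1}\supp w_j$ and to the map $\omega\mapsto v^{(n)}$. We get a unit field $f_n$ with values in $H^{(n)}$.

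\textbf{Step 2:} The definition of $F$.
For $t=n+a$ with $0\leq a\leq1$, put
\[w_t=(1-a)w_n+aw_{n+1},\qquad f_t=\sqrt{1-a}\,f_n+\sqrt a\,f_{n+1}.\]
Fix a continuous $u:\R\to[0,1]$ that is $0$ on $(-\infty,0.55]$ and $1$ on $[0.57,\infty)$, and define
\[\chi_t(g,\omega)=w_t(g^{-1}\omega)\,u\big(\re\ip{f_t(g,\omega)}{v'}\big).\]
Expressions containing the factor $w_t(g^{-1}\omega)$ are extended by zero to $\omega\notin W$, and they remain continuous. We claim that
\begin{equation}\label{eq:small}
\chi_t(g,\omega)>0\ \text{ and }\ \chi_t(h,\omega)>0\quad\Longrightarrow\quad g^{-1}h\in L_{n+1}.
\end{equation}
Otherwise lemma \ref{weights}, used for $f_n$ and $f_{n+1}$, would give
\[1.1<\re\ip{f_t(g,\omega)+f_t(h,\omega)}{v'}\leq1.7\norm{v'}+6\delta<1.05 .\]

When the measure $\chi_t(\cdot,\omega)\lambda^x$ is non-zero, let $m_{t,\omega}$ be its normalization. For $\nu\in\Prob(G^x)$, put $\bar\chi=\int\chi_t(g,\omega)\,d\nu(g)$ and
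\[m=m(t,\nu,\omega)=\bar\chi\,m_{t,\omega}+(1-\bar\chi)\,\nu .\]
Here $m_{t,\omega}$ is defined as soon as $\bar\chi>0$. By \eqref{eq:small}, $m$ is supported in $\supp\nu\cup(\supp\nu)L_{n+1}$, and it depends continuously on $(t,\nu,\omega)$. We set
\[F_t(\nu,\omega)=\tfrac45\,\xi_m+\tfrac35\int w_t(g^{-1}\omega)f_t(g,\omega)\,d\nu(g).\]
This map is continuous and equivariant. The two terms are orthogonal, so its norm is at most $1$.

\textbf{Step 3:} The two properties.
Suppose that $d(\omega,F_t(\nu,\omega))\leq\delta$. Then $\tau\leq1+\delta$ and $\re\ip{v^{(0)}}{\xi_m}\geq\frac45-\delta$. This proves 1).

For 2) we may assume that $t\in[n,n+1]$. As $\nu$ is supported in $K_n$, the measure $m$ is supported in $K_nL_{n+1}$, so $\omega\in C_n$. For every $g\in K_n\cap G^x$ we therefore have $w_t(g^{-1}\omega)=1$ and $\norm{f_t(g,\omega)-f_t(x,\omega)}\leq\epsilon_n$. Since $v'$ is within $\delta$ of $\frac35\int f_t\,d\nu$, it follows that
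\[\re\ip{f_t(g,\omega)}{v'}\geq\tfrac35(1-2\epsilon_n)-\delta>0.57 .\]
So $\chi_t(\cdot,\omega)=1$ on $K_n\cap G^x$, and $m(t,\nu,\omega)=m_{t,\omega}=m(t,\nu',\omega)$. The first terms of $F_t(\nu,\omega)$ and $F_t(\nu',\omega)$ are thus equal, and the second terms differ by at most $2\epsilon_n$.
\end{proof}

\section{A Dirac element for locally compact groupoids}\label{sec:dirac}

In this section we make no assumption about expanders. We construct a proper $G$-algebra $P$ over $W$ and a class $D\in KK^G(P,C_0(X))$, and in theorem \ref{dirac} we compute this class over proper $G$-spaces.

We use Le Gall's equivariant $KK$-theory \cite{LG99}, and $G$-algebras are separable. Besides the Kasparov product, pull-backs and Morita invariance, we need the six-term exact sequences for extensions that have an equivariant $C_0(X)$-linear completely positive contractive (c.p.c.)\ section, see \cite[Section 5]{Tu99a}. We use them only in the following form: if the ideal of such an extension is $KK^G$-equivalent to $0$, then the quotient map is a $KK^G$-equivalence.

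By the stabilization theorem in the form of \cite{MP84}, we can identify $H$ with a constant field $X\times\cH$. Then $G$ acts through a strongly continuous homomorphism $g\mapsto U_g$ into the unitary group of $\cH$. Fix an orthonormal basis, and let $E_j$ be the projection onto the first $j$ basis vectors. The functions $g\mapsto U_gE_jU_g^*-E_j$ are uniformly bounded and tend to $0$ weakly at each point, so they tend to $0$ weakly in $C(K_n,\cK(\cH))$. Hence there is a convex combination $e_n$ of the $E_j$, $j\geq n$, with $\|U_ge_nU_g^*-e_n\|\leq2^{-n}$ on $K_n$. The diagonal operator $h=\sum_n(1-e_n)$ is positive and has compact resolvent. Moreover, $U_ghU_g^*-h$ is bounded and norm continuous in $g$.

Let $\cF=S(\cH)\otimes\Lambda(\cH)$ be the tensor product of the symmetric and antisymmetric Fock spaces, with creation operators $a^*(\xi)$ and $b^*(\xi)$. The $U_g$ induce unitaries on $\cF$ that fix the vacuum. Let $\sigma$ be the parity operator of $\Lambda(\cH)$ and put $C(\xi)=b^*(\xi)+b(\xi)$, so that $C(\xi)^2=\norm\xi^2$. All C$^*$-algebras below are regarded as ungraded.

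For a self-adjoint operator $M$ on $\cH$, let $Q(M)$ be the odd derivation of $\cF$ that acts as $\left(\begin{smallmatrix}0&M\\M&0\end{smallmatrix}\right)$ on the one-particle space $\cH\oplus\cH$. It is linear in $M$ and preserves the total number of particles, and its square is the derivation induced by $M^2$. If $M$ is diagonal with eigenvalues $\mu_j$, then
\[Q(M)=\sum_j\mu_j(a_j^*b_j+a_jb_j^*),\qquad Q(M)^2=\sum_j\mu_j^2(a_j^*a_j+b_j^*b_j).\]
Suppose that $M\geq\mu>0$ and that $M'-M$ is bounded. On the $k$-particle space we have $\norm{Q(M'-M)}\leq\sqrt k\norm{M'-M}$ and $|Q(M)|\geq\sqrt k\,\mu$. So the resolvent identity gives
\begin{equation}\label{eq:res}
\norm{(Q(M')+i)^{-1}-(Q(M)+i)^{-1}}\leq\norm{M'-M}/\mu .
\end{equation}

For $t\geq1$ put $M_t=t^{-1}+t^{-2}h$, $Q_t=Q(M_t)$ and $R_t=(1+Q_t^2)^{-1}$. The diagonal formulas show that the resolvent of $Q_t$ is compact and norm continuous in $t$. Let $\mathcal E\subseteq C_b([1,\infty),\cK(\cF))$ be the C$^*$-algebra generated by $\mathcal J=C_0([1,\infty),\cK(\cF))$ and by the families $wR_tw'$ and $wQ_tR_tw'$, where $w,w'$ are words in $\sigma$ and the $C(\xi)$. Put $\mathcal B=\mathcal E/\mathcal J$. Tensoring with $C_0(X)$, we obtain an extension
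\[0\longrightarrow J\longrightarrow E\stackrel q\longrightarrow B\longrightarrow0 .\]
Conjugation by $U_g$ fixes $\sigma$ and sends $C(\xi)$ to $C(U_g\xi)$. By \eqref{eq:res}, it moves $(Q_t+i)^{-1}$ by at most $\|U_ghU_g^*-h\|/t$. So this is an extension of $G$-algebras, and the classes $R$ and $QR$ of the families $R_t$ and $Q_tR_t$ are invariant. The ideal $J$ is equivariantly contractible.

\begin{lem}\label{centre}
The algebra $\mathcal B$ is nuclear. There is a non-degenerate equivariant $*$-homomorphism from $C_0(\Omega)$ into the centre of $B$ under which $R$ corresponds to $(1+\tau^2)^{-1}$. In the fibre of $B$ over $(v,\tau)$, the element $Q=(1+\tau^2)QR$ satisfies
\[Q^2=\tau^2,\qquad QC(\xi)+C(\xi)Q=2\re\ip v\xi,\qquad\sigma Q=-Q\sigma .\]
\end{lem}
\begin{proof}
Consider first vectors $\xi,\xi'$ that are finite combinations of basis vectors. On the algebraic Fock space we have
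\[[Q_t^2,C(\xi)]=b^*(M_t^2\xi)-b(M_t^2\xi),\qquad Q_tC(\xi)+C(\xi)Q_t=a^*(M_t\xi)+a(M_t\xi).\]
The first formula shows that $\norm{[Q_t^2,w]}\to0$ for every word $w$ in such generators. Since $[w,R_t]=R_t[Q_t^2,w]R_t$, both $[w,R_t]$ and $Q_t[w,R_t]$ tend to $0$. Hence $R$ is central in $\mathcal B$, and the family $w'Q_twR_t$ represents $w'(QR)w$.

By the second formula, $Q_tC(\xi)+C(\xi)Q_t$ commutes with $C(\xi')$. Multiplying on the right by $R_t$, we see that $z_\xi=(QR)C(\xi)+C(\xi)(QR)$ commutes with $C(\xi')$. It commutes with $\sigma$, and also with $QR$ because $(QR)^2=R-R^2$. So $z_\xi$ is central, and by continuity this holds for all $\xi\in\cH$.

In an irreducible representation of $\mathcal B$, the element $R$ is a non-zero scalar $(1+\tau^2)^{-1}$. The map $\xi\mapsto\frac12(1+\tau^2)z_\xi$ is then a real linear functional of norm at most $\tau$, so it equals $\re\ip v\cdot$ for a unique $v$ with $\norm v\leq\tau$. This defines a continuous equivariant map from the spectrum of $B$ to $\Omega$. The Dauns-Hofmann theorem gives the homomorphism. It takes values in $B$, because every $f\in C_c(\Omega)$ is a multiple of $R$.

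Finally, $\mathcal B$ is the closure of the increasing union of the subalgebras obtained by allowing only $\xi\in E_j\cH$. An irreducible representation of such a subalgebra is generated by $2j+2$ self-adjoint operators whose anticommutators are scalars. So these subalgebras are subhomogeneous, and $\mathcal B$ is nuclear.
\end{proof}

Let $P=C_0(W)B$, with inclusion $\iota:P\to B$. This is a proper $G$-algebra. By the Choi-Effros theorem, applied to $\mathcal B$, the map $q$ has a $C_0(X)$-linear c.p.c.\ section $\psi$. It need not be equivariant.

We now define Bott projections. Let $\theta:\R\to[-\pi,\pi]$ be the odd function with $\theta(a)=\pi\min(1,a/\delta)$ for $a\geq0$. For a self-adjoint $T$ that anticommutes with $\sigma$, put
\[\Pi(T)=\tfrac12\big(1+\sigma\cos\theta(T)+\sin\theta(T)\big),\qquad e=\tfrac12(1-\sigma).\]
Then $\Pi(T)$ is a projection. It depends uniformly continuously on $T$, and it agrees with $e$ where $|T|\geq\delta$. For a bounded norm continuous map $\xi$ on $\Omega$ with $\xi(\omega)\in H_{\rho(\omega)}$, we define, fibrewise over $\Omega$,
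\[\beta(\xi)=\Pi\big(Q-C(\xi)\big)\in M(B).\]
By lemma \ref{centre} we have $(Q-C(\xi))^2=d(\omega,\xi(\omega))^2$ in the fibre over $\omega$. Therefore
\begin{equation}\label{eq:support}
\beta(\xi)-e\quad\text{is supported in}\quad\{\omega:d(\omega,\xi(\omega))\leq\delta\}.
\end{equation}
This set is compact over compact subsets of $X$. So $C_0(X)(\beta(\xi)-e)$ lies in $B$, and it lies in $P$ if the set is contained in $W$.

Almost invariant projections give $KK$-classes by an Eilenberg swindle. Let $A$ be a $G$-algebra with an invariant projection $e\in M(A)$. An \emph{almost invariant path} is a family of projections $(p_t)_{t\geq1}$ in $M(A)$ such that
\begin{itemize}
\item $t\mapsto f(p_t-e)$ is a continuous map into $A$, for every $f\in C_0(X)$;
\item $\norm{g\cdot p_t(s(g))-p_t(r(g))}\to0$ as $t\to\infty$, uniformly on compact subsets of $G$.
\end{itemize}
Choose $t_k\to\infty$ so slowly that $f(p_{t_{k+1}}-p_{t_k})\to0$ for all $f\in C_0(X)$. On $\ell^2(\N)\otimes A$, let $S$ be the unilateral shift, let $p=\operatorname{diag}(p_{t_k})$, and put
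\[V=(Sp+1-p)^*(Se+1-e).\]
We compute modulo operators that become compact after multiplication by $C_0(X)$. Then $p$ commutes with $S$, so both brackets are isometries. Their range projections $1-p(1-SS^*)$ and $1-e(1-SS^*)$ agree, so $V$ is unitary. By the second condition, $V$ satisfies the equivariance condition for a Kasparov cycle. We denote its class by $\langle p_t\rangle\in KK^G(C_0(X),A)$.

We will use a single sequence $(t_k)$ for all paths that occur. The construction is compatible with pull-backs, quotient maps and inclusions of ideals. It is homotopy invariant, as we see by applying it to $C([0,1],A)$. Two paths whose difference tends to $0$ locally uniformly on $X$ give the same class. For a constant path $e+p_0$ with $p_0$ invariant and orthogonal to $e$, the operator $V$ is an invariant coisometry, and the class is that of its kernel $p_0A$.

\begin{theo}\label{dirac}
There is a class $D\in KK^G(P,C_0(X))$ with the following property. For every proper $G$-space $Y$, with anchor map $\rho$, there is $D_Y\in KK^{Y\rtimes G}(\rho^*B,C_0(Y))$ such that
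\[\rho^*D=\rho^*[\iota]\otimes D_Y\qquad\text{and}\qquad\rho^*\langle\beta(0)\rangle\otimes D_Y=1 .\]
\end{theo}

The lack of an equivariant section of $q$ is overcome by the next lemma. For groups, results of this kind are due to Kasparov and Skandalis \cite{KS03}.

\begin{lem}\label{lift}
There is a class $\tilde\iota\in KK^G(P,E)$ with $\tilde\iota\otimes[q]=[\iota]$.
\end{lem}
\begin{proof}
Let $\mathcal N=B\otimes_\psi E$ be the Stinespring module of $\psi$. It is a Hilbert $E$-module with a left action of $B$, the two actions of $C_0(X)$ agree, and $\mathcal N\otimes_qB\cong B$ as a bimodule. We make it equivariant by induction. Let $\cM_x$ be the completion of the compactly supported continuous sections $g\mapsto m(g)\in\mathcal N_{s(g)}$ over $G^x$, with
\begin{gather*}
\ip m{m'}=\int g\cdot\ip{m(g)}{m'(g)}\,d\lambda^x(g),\\
(\pi(b)\,m\,y)(g)=(g^{-1}\cdot b)\,m(g)\,(g^{-1}\cdot y)\qquad(b\in B_x,\ y\in E_x).
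\end{gather*}
With left translation, these form an equivariant Hilbert $E$-module $\cM$, on which $\pi$ is an equivariant representation of $B$. We add to $\cM$ a summand $J$ on which $\pi=0$. Then the kernel $\cK(\cM J)$ of the surjection $\cK(\cM)\to\cK(\cM\otimes_qB)$ is equivariantly Morita equivalent to $J$.

Let $c$ be a cut-off function on $W$. The map that sends $b$ to the section $g\mapsto c^{1/2}(g^{-1}\cdot b)$ is an equivariant isometric bimodule map $P\to\cM\otimes_qB$. It induces an equivariant homomorphism $\vartheta:P\to\cK(\cM\otimes_qB)$ whose class in $KK^G(P,B)$ is $[\iota]$. Moreover $\pi(b)\vartheta(b')=\vartheta(bb')$.

We lift $\vartheta$ equivariantly. Write $c=\sum_jc_j^2$ as a locally finite sum with $0\leq c_j\in C_c(W)$, and choose $u_j\in C_c(W,[0,1])$ with $u_jc_j=c_j$. Lift $\vartheta(u_j)$ to a positive contraction $T_j\in\cK(\cM)$. Then $k_j=\pi(c_j)T_j\pi(c_j)$ lifts $\vartheta(c_j^2)$, and $0\leq k_j\leq\pi(c_j^2)$. For $n\in\N$ and $f\in C_c(G,[0,1])$, the formula
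\[T(x)=\sum_{j\leq n}\int f(g)\,g\cdot k_j(s(g))\,d\lambda^x(g)\]
therefore defines a positive contraction $T\in\cK(\cM)$. Let $b\in C_c(W)B$. By the support property of $c$, the elements $T\pi(b)$ and $\pi(b)T$ do not depend on $(n,f)$ once $n$ is large and $f=1$ on a large compact set. Let $\Psi(b)$ be the eventual value of $T\pi(b)T$. Then $\Psi$ extends to a $C_0(X)$-linear c.p.c.\ map $P\to\cK(\cM)$ that lifts $\vartheta$. It is equivariant by invariance of the Haar system.

Let $E'$ be the algebra of pairs $(b,k)\in P\oplus\cK(\cM)$ such that $k$ lifts $\vartheta(b)$. The projection $q':E'\to P$ has the equivariant section $b\mapsto(b,\Psi(b))$, and its kernel $\cK(\cM J)$ is $KK^G$-equivalent to $0$. So $[q']$ is invertible. The class $[\cM]\in KK^G(E',E)$ satisfies $[\cM]\otimes[q]=[q']\otimes[\iota]$, and we take $\tilde\iota=[q']^{-1}\otimes[\cM]$.
\end{proof}

\begin{proof}[Proof of theorem \ref{dirac}]
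Evaluation at $t=1$ represents $E$ by compact operators on $C_0(X,\cF)$. This gives a class $[\mathrm{ev}]\in KK^G(E,C_0(X))$, and we put $D=\tilde\iota\otimes[\mathrm{ev}]$.

Let $c$ be a cut-off function on $Y$, and define probability measures
\begin{equation}\label{eq:nu}
d\nu_y(g)=c(g^{-1}y)\,d\lambda^{\rho(y)}(g).
\end{equation}
The maps $\int g\circ\psi_{s(g)}\circ g^{-1}\,d\nu_y(g)$ form an equivariant c.p.c.\ section of $\rho^*q$. So $\rho^*[q]$ is invertible, and we put $D_Y=(\rho^*[q])^{-1}\otimes\rho^*[\mathrm{ev}]$. The first identity follows from lemma \ref{lift}.

For the second one, put $h_y=h+\int(U_ghU_g^*-h)\,d\nu_y(g)$. This is an equivariant family of positive operators with compact resolvent, and $h_y-h$ is bounded and norm continuous in $y$. By \eqref{eq:res}, the projections $\Pi(Q(t^{-1}+t^{-2}h_y))$ define an invariant projection $\tilde p\in M(\rho^*E)$ that lifts $\beta(0)$, with $C_0(Y)(\tilde p-e)\subseteq\rho^*E$. Hence
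\[\rho^*\langle\beta(0)\rangle\otimes D_Y=\langle\tilde p\rangle\otimes\rho^*[\mathrm{ev}].\]
The operator $Q(1+h_y)$ vanishes on the vacuum, and its absolute value is at least $1$ on the orthogonal complement. So at $t=1$ the projection $\tilde p$ is the sum of $e$ and the projection onto the vacuum. The class is therefore that of the trivial line bundle.
\end{proof}

\section{Split-injectivity of the assembly map}\label{sec:bc}

We now combine the two previous sections, and we prove the converse. Let $\underline EG$ be the universal proper $G$-space.

\begin{defi}[\cite{Tu99a}]
The groupoid $G$ \emph{has a $\gamma$-element} if there are a proper $G$-algebra $P$ and classes $\eta\in KK^G(C_0(X),P)$ and $D\in KK^G(P,C_0(X))$ such that the pull-back of $\eta\otimes D$ to $\underline EG\rtimes G$ equals $1$.
\end{defi}

Tu proved that in this case the assembly map
\[\mu_A:K_*^{\mathrm{top}}(G;A)\to K_*(A\rtimes_rG)\]
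is split-injective for every $G$-algebra $A$, see \cite[Section 5]{Tu99a} or \cite[Theorem 7.2]{GJV19}.

\begin{theo}\label{main}
For a locally compact, second countable, Hausdorff groupoid $G$ with a Haar system, the following conditions are equivalent.
\begin{itemize}
\item[$1)$] $G$ contains no expanders.
\item[$2)$] $G$ has a $\gamma$-element.
\item[$3)$] $\mu_A$ is split-injective for every separable $G$-C$^*$-algebra $A$.
\item[$4)$] The image of $\mu_A$ is a direct summand of $K_*(A\rtimes_rG)$ for every separable $G$-C$^*$-algebra $A$.
\end{itemize}
\end{theo}
\begin{proof}
The implication 2)$\Rightarrow$3) is Tu's theorem, and 3)$\Rightarrow$4) is immediate.

\textbf{1)$\Rightarrow$2):}
Let $F$ be as in theorem \ref{fixed}, and let $P$ and $D$ be as in section \ref{sec:dirac}. We write $F_t(g,\omega)$ when $\nu$ is the point mass at $g$. Put $\xi_t(\omega)=F_t(\rho(\omega),\omega)$ and $p_t=\beta(\xi_t)$. By \eqref{eq:support} and property 1) of $F$, we have $C_0(X)(p_t-e)\subseteq P$.

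Let $\nu,\nu'\in\Prob(G^x)$ be supported in $K_n$, and let $t\geq n$. At each $\omega\in\Omega_x$, property 2) of $F$ leaves two possibilities. Either both $F_t(\nu,\omega)$ and $F_t(\nu',\omega)$ are at distance more than $\delta$ from $\omega$, in which case both Bott projections equal $e$ there, or the two vectors are within $1/n$ of each other. Hence
\begin{equation}\label{eq:close}
\norm{\beta(F_t(\nu,\cdot))-\beta(F_t(\nu',\cdot))}\to0\qquad\text{as }t\to\infty,
\end{equation}
uniformly in $x$ and in $\nu,\nu'$ supported in a given compact set. By equivariance we have $g\cdot p_t(s(g))=\beta(F_t(g,\cdot))$. So $(p_t)$ is an almost invariant path for $P$.

Let $Y=\underline EG$, and let $\nu_y$ be as in \eqref{eq:nu}. The projections
\[p_{t,a}(y)=\beta\big(aF_t(\nu_y,\cdot)\big),\qquad a\in[0,1],\]
form a path of exactly invariant projections for the $Y\rtimes G$-algebra $C([0,1],\rho^*B)$. Choose a sequence $(t_k)$ that is slow enough for both paths, and define $\eta=\langle p_t\rangle\in KK^G(C_0(X),P)$. By \eqref{eq:close}, the difference $\rho^*p_t-p_{t,1}$ tends to $0$ locally uniformly on $Y$. Therefore
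\[\rho^*(\eta\otimes[\iota])=\langle p_{t,1}\rangle=\langle p_{t,0}\rangle=\rho^*\langle\beta(0)\rangle .\]
Theorem \ref{dirac} now gives $\rho^*(\eta\otimes D)=1$.

\textbf{4)$\Rightarrow$1):}
Let $\phi_n:\Theta_n\to G^{x_n}$ be a weak embedding of an expander. We may assume that $|\Theta_n|\geq2$ for all $n$. Let $K$ be a symmetric compact set that contains $\phi_n(a)^{-1}\phi_n(b)$ for all adjacent $a,b$. We construct an algebra $A$ that violates 4).

\textbf{Step 1:} The coefficients.
Put $\cD_n=B(\ell^2\Theta_n)\otimes M_2(\mathbb C)^{\otimes n}$. Let $\cD\subseteq\prod_n\cD_n$ be the separable unital C$^*$-algebra generated by
\begin{itemize}
\item the algebras $\cD_n$;
\item the sequence $\Delta=(\Delta_n\otimes1)_n$ of graph Laplacians;
\item for each $k$, the copy of $M_2(\mathbb C)^{\otimes k}$ that acts on the first $k$ matrix factors for $n\geq k$, and as $0$ for $n<k$.
\end{itemize}
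By expansion, $0$ is isolated in the spectrum of $\Delta$. So its kernel projection $p=(p_n)$ lies in $\cD$. Here $p_n$ is the projection onto the constant functions tensored with $1$, and it has rank $2^n$. Since $p$ commutes with each copy of $M_2(\mathbb C)^{\otimes k}$, we have
\begin{equation}\label{eq:div}
[p]-\sum_{n<k}[p_n]\in2^kK_0(p\cD p)\qquad\text{for all }k.
\end{equation}

Let $G$ act on $Z_n=G_{x_n}$ by left multiplication, and define
\[j:C_0(G)\to\prod_nC_0(Z_n,\cD_n),\qquad j(f)(z)=\operatorname{diag}\big(f(z\phi_n(a))\big)_{a\in\Theta_n}\otimes1\quad(z\in Z_n).\]
Let $N$ be the C$^*$-algebra generated by $\cD\,j(C_0(G))\,\cD$. It is a separable $C_0(X)$-algebra, and it contains the ideal $I=\bigoplus_nC_0(Z_n,\cD_n)$. As $r$ and $s$ are open, $r^*N$ and $s^*N$ are faithfully represented as algebras of functions of the pairs $(g,z)$ with $r(z)=r(g)$ and with $r(z)=s(g)$, respectively. The homeomorphism $(g,z)\mapsto(g,gz)$ identifies these two algebras, because left translation identifies $r^*C_0(G)$ with $s^*C_0(G)$. So $N$ is a $G$-algebra, $j$ is equivariant, $\cD$ consists of invariant multipliers, and $I$ is invariant. We let $A$ be the mapping cone
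\[A=\{(b,f)\in N\oplus C_0([0,1),N/I):f(0)=b+I\}.\]

\textbf{Step 2:} A ghost projection.
Restriction to $Z_n$ gives a homomorphism
\[\pi_n:N\rtimes_rG\to C_0(Z_n,\cD_n)\rtimes G=\cK(L^2(Z_n,\lambda_{x_n}))\otimes\cD_n .\]
The algebra $N\rtimes_rG$ acts faithfully on the Hilbert $N$-module $L^2(G,N)$. The localization of this representation at a point $z\in Z_n$ is $\pi_n$, where $G_{r(z)}$ is identified with $Z_n$ by $g\mapsto gz$. So $\bigoplus_n\pi_n$ is faithful.

Choose $0\leq\zeta\in C_c(G)$ with $\int\zeta^2\,d\lambda_x=1$ for $x\in s(K)$. The formula $(V_nu)(z)=j(\zeta)(z)u$ defines an isometry from $\ell^2\Theta_n\otimes\mathbb C^{2^n}$ into the space of $\pi_n$. Let $y\in\cD$ have finite propagation with respect to the graph metrics. Then
\[(g,z)\mapsto j(\zeta)(z)\,y\,j(\zeta)(g^{-1}z)\]
is a compactly supported section of $r^*N$, and its image under $\pi_n$ is $V_ny_nV_n^*$. Such elements $y$ are dense in $\cD$. So there is a $*$-homomorphism $\kappa:\cD\to N\rtimes_rG$ with $\pi_n\kappa(y)=V_ny_nV_n^*$.

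For a compact $L\subseteq G$ and $z\in Z_n$ we have
\[\norm{1_{Lz}V_np_n}^2\leq|\phi_n^{-1}(z^{-1}L^{-1}\supp\zeta)|\,/\,|\Theta_n| .\]
By the definition of a weak embedding, this tends to $0$ as $n\to\infty$, uniformly in $z$. So the coefficients of $\kappa(p)$ with respect to compactly supported vectors of $L^2(G,N)$ lie in $I$. This means that $\kappa(p)$ vanishes in $(N/I)\rtimes_rG$. Since $A\rtimes_rG$ is the mapping cone of $N\rtimes_rG\to(N/I)\rtimes_rG$, we obtain a $*$-homomorphism
\[\kappa':p\cD p\to A\rtimes_rG,\qquad\kappa'(y)=(\kappa(y),0).\]
The $\pi_n$ induce rank homomorphisms $\rk_n:K_0(A\rtimes_rG)\to\Z$. The class $u=\kappa'_*[p]$ satisfies $\rk_n(u)=2^n$ for every $n$.

\textbf{Step 3:} The image of $\mu_A$ is not a summand.
Let $\Lambda$ be the image of $K_0(I\rtimes G)=\bigoplus_n\Z$ in $K_0(A\rtimes_rG)$. The quotient $A/I$ is equivariantly contractible, the full crossed product is exact, and $\mu_A$ factors through the $K$-theory of the full crossed product. So the image of $\mu_A$ in degree $0$ is contained in $\Lambda$. Conversely, $Z_n$ is a proper cocompact $G$-space, and the assembly map sends the unit of $KK^G(C_0(Z_n),C_0(Z_n))$ to the class of a cut-off projection, which has rank one. By naturality, the image of $\mu_A$ in degree $0$ is exactly $\Lambda$.

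Suppose that $K_0(A\rtimes_rG)=\Lambda\oplus\Lambda'$, and write $u=u_0+u'$ accordingly. The classes $\kappa'_*[p_n]$ lie in $\Lambda$. So \eqref{eq:div} shows that $u'$ is divisible by every power of $2$, and hence $\rk_n(u')=0$ for all $n$. But $\rk_n(u_0)=0$ for all large $n$. This contradicts $\rk_n(u)=2^n$.
\end{proof}

We finish with two consequences. When $G$ is a group, the split-injectivity in the first one is \cite[Theorem 3.5]{DL15}. The maps $u_x$ are not required to be continuous or measurable in any variable.

\begin{cor}\label{cor:ue}
Suppose that there are maps $u_x:G^x\to\ell^2$, $x\in X$, such that
\begin{itemize}
\item for every compact $K\subseteq G$, the distances $\norm{u_x(g)-u_x(h)}$ with $x\in X$ and $g^{-1}h\in K$ are bounded;
\item for every $R>0$ and every compact $C\subseteq X$, the set of all $g^{-1}h$ with $s(g),s(h)\in C$ and $\norm{u_x(g)-u_x(h)}\leq R$, where $x=r(g)=r(h)$, is precompact.
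\end{itemize}
Then $G$ has a $\gamma$-element, and $\mu_A$ is split-injective for every separable $A$. This applies to every Hausdorff holonomy groupoid of a foliation of a compact manifold for which the holonomy covers of the leaves embed uniformly into Hilbert space with common control functions.
\end{cor}
\begin{proof}
Let $(\phi_n)$ be a weak embedding of an expander. The maps $u_{x_n}\circ\phi_n$ are uniformly Lipschitz. By the spectral gap, each of them sends at least half of $\Theta_n$ into a ball whose radius does not depend on $n$. The sources of all the $\phi_n(a)$ lie in one compact set. So the image of this half under $\phi_n$ is $L$-small for a fixed compact $L$, which is impossible. Now apply theorem \ref{main}.
\end{proof}

\begin{cor}
Let $G_1$ and $G_2$ be l.c.s.c.\ groups such that $G_1$ embeds uniformly into $G_2$, with respect to proper left-invariant metrics. If the assembly map of $G_2$ is split-injective for all separable coefficients, then so is that of $G_1$. In particular, this property and the existence of a $\gamma$-element are coarse invariants. Both fail for the groups containing expanders that were constructed by Gromov \cite{G03} and Osajda \cite{O20}.
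\end{cor}
\begin{proof}
A weak embedding followed by a uniform embedding is a weak embedding. So all statements follow from theorem \ref{main}.
\end{proof}

\end{document}
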